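\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Classical}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\RG}{R\Gamma}

\begin{document}
\title{A reciprocity law for residually reducible Galois deformations and Greenberg's conjecture for almost all levels}
\author{Claude}
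\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Iwasawa invariants of Selmer groups of residually reducible ordinary Galois deformations, in the parity left open by Greenberg and Vatsal. They are governed by a Laurent series over a finite field which depends linearly on the residual extension class. We prove a reciprocity law which expresses this series through Frobenius elements in one fixed three-dimensional representation. As applications, we prove Greenberg's $\mu=0$ conjecture for the residually reducible eigenforms of almost all levels at a regular prime, its analogue for Hida families, and the conjecture for $100\%$ of the semistable elliptic curves with a rational point of order $5$ or $7$. We also find the exact distribution of the $\lambda$-invariant at Mazur's Eisenstein primes. We do not prove the conjecture for every level.
\end{abstract}

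\tableofcontents

\section{Introduction}
Let $p$ be an odd prime and $\Q_\infty$ the cyclotomic $\Z_p$-extension of $\Q$, with Galois group $\Gamma$. The Selmer group over $\Q_\infty$ of a $p$-ordinary cusp form depends on the choice of a stable lattice. Greenberg conjectured that some lattice has $\mu$-invariant zero (\cite[Conjecture 1.11]{Gr}, stated there for elliptic curves). If the residual representation is reducible, one of its characters is even and the other is odd. When the ordinary line carries the even character, the answer is classical.

\begin{Classical}[{\cite[Theorem 1.3]{GV}}]
Let $E/\Q$ have good ordinary reduction at $p$. If $E[p]$ has a stable line which is ramified at $p$ and even, or unramified at $p$ and odd, then $\mu=0$.
\end{Classical}

In that parity, as in the residually irreducible case \cite{EPW}, the $\lambda$-invariant depends only on the residual semi-simplification and on local terms.

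The other parity contains every semistable elliptic curve with a $p$-isogeny, and all of Mazur's Eisenstein primes $p\geq5$ of prime level \cite{Ma}. Here $\mu$ does depend on the lattice. Ochiai \cite{Oc} and Yan \cite{Ya} determined this dependence in Hida families: the characteristic ideals are obtained from that of a minimal lattice $\TT^{\min}$ by multiplying by divisors of the Eisenstein ideal. What remains is to understand $\TT^{\min}$ itself. Trifkovi\'c \cite{Tr} proved $\mu=0$ for infinitely many curves with $p=3,5$. Bella\"iche--Pollack \cite{BP} and Pollack--Wake \cite{PW} treated families in which $U_p-1$ generates the Eisenstein ideal, so that $\lambda=0$. The theorem of Geng--Zhai \cite{GZ} for all large $p$ does not reach Eisenstein primes. Lin and Yin \cite{LY} have announced the conjecture for elliptic curves at all odd Eisenstein primes. This would contain the case $i=0$ of Theorem \ref{ell} below. We do not use it, and Remark \ref{LYrem} describes a step which we could not justify.

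In this paper, we compute the invariants of the minimal lattice in terms of Frobenius elements. Let $\F$ be a finite field of characteristic $p$ and $\omega$ the mod $p$ cyclotomic character. We fix characters $\psi,\varphi:G_\Q\to\F^\times$ satisfying the following conditions.
\begin{list}{}{}
\item[(Par)] The character $\psi$ is even and $\varphi$ is odd.
\item[($p$-dist)] The restrictions of $\psi$ and $\varphi$ to $G_{\Q_p}$ are distinct.
\end{list}
Let $N_1$ be the product of the primes $\ell\neq p$ at which $\psi$ or $\varphi$ ramifies. A \emph{level} is a positive multiple $N$ of $N_1$ which is prime to $p$. Let $G_N$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, and put
\[
B(N):=\mathrm{Ker}\left[H^1(G_N,\psi\varphi^{-1})\to H^1(\Q_p,\psi\varphi^{-1})\right],\qquad B:=\bigcup_N B(N).
\]
A class $b\in B$ defines an extension $0\to\psi\to V_b\to\varphi\to0$. It has a unique line $V_b^+$ on which $G_{\Q_p}$ acts by $\varphi$.

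Let $R$ be a complete Noetherian local ring with maximal ideal $\mm$ and finite residue field $\F'\supset\F$. An \emph{ordinary lattice} is a free $R$-module $\TT$ of rank two with a continuous action of some $G_N$, together with a $G_{\Q_p}$-stable direct summand $F^+\TT$ of rank one. We say that it \emph{lifts} $b\in B\otimes\F'$ if $(\TT,F^+\TT)$ reduces to $(V_b,V_b^+)$. Put $A:=\TT\otimes_RR^\vee$ and $A^-:=(\TT/F^+\TT)\otimes_RR^\vee$. Let $X(\TT)$ be the Pontryagin dual of Greenberg's Selmer group
\[
\mathrm{Ker}\Big[H^1(\Q_\infty,A)\to\prod_{v\nmid p}H^1(I_v,A)\times H^1(I_p,A^-)\Big].
\]
We write $\mu(\TT)=0$ if $X(\TT)$ is finitely generated over $R$. When $R$ is the ring of integers $\mathcal O$ of a finite extension of $\Q_p$, this means that $X(\TT)$ is $\mathcal O[[\Gamma]]$-torsion with $\mu$-invariant zero, and we put $\lambda(\TT):=\mathrm{rank}_{\mathcal O}X(\TT)$.

For $\ell\neq p$, let $s_\ell$ be the number of primes of $\Q_\infty$ above $\ell$. For a representation $W$ over $\F$ or $\mathcal O[1/p]$, let $e_\ell(W)$ be the number of eigenvalues of $\Fr_\ell$ on $W_{I_\ell}$ whose reduction is $\ell$. Let $\Omega:=\F[[\Gamma]]=\F[[T]]$ and $\K:=\F((T))$. Let $\kappa:G_\Q\to\Omega^\times$ be the tautological character and put $\eta:=\omega\varphi\psi^{-1}$.

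\begin{thm}\label{rec}
There exist a linear map $\LL:B\to\K$, a level $N_0$ and a continuous function
\[
\Phi:\{\sigma\in G_{N_0}\mid \eta(\sigma)=1,\ \kappa(\sigma)\neq1\}\to\K,
\]
depending only on $(\psi,\varphi)$, with the following properties.
\begin{enumerate}
\item[(1)] If $\TT$ lifts $b$, then $\mu(\TT)=0$ if and only if $\LL(b)\neq0$.
\item[(2)] If moreover $R=\mathcal O$, $\TT[1/p]$ is irreducible and $\LL(b)\ne0$, then
\[
\lambda(\TT)=\ord_T\LL(b)+\sum_{\ell\neq p}s_\ell\big(e_\ell(\psi)+e_\ell(\varphi)-e_\ell(\TT[1/p])\big).
\]
\item[(3)] For every $b\in B$ we have
\[
\LL(b)=\LL_0(b)+\sum_{\ell}r_\ell(b)\,\Phi(\Fr_\ell).
\]
Here $\ell$ runs over the primes $\ell\nmid N_0p$ at which $b$ ramifies, $r_\ell(b)\in\F^\times$, and $\LL_0$ is a linear map with finite image, which is zero if $N_0=1$.
\item[(4)] Every fibre of $\Phi$ has Haar measure zero, and $\Phi(g\sigma g^{-1})=\eta(g)\Phi(\sigma)$.
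\end{enumerate}
\end{thm}

Theorem \ref{rec} is proved in \S3, where $\Phi$ is given explicitly. It turns Greenberg's conjecture in this parity into a statement on the linear independence of the series $\Phi(\Fr_\ell)$. A set of $r$-tuples of primes has \emph{density one} if it contains $(1+o(1))\pi(X)^r$ tuples with all entries at most $X$.

\begin{thm}\label{dens}
Let $M$ be a level and $r\geq1$. For a set of $r$-tuples of primes $(\ell_1,\dots,\ell_r)$ of density one, the kernel of $\LL$ on $B(M\ell_1\cdots\ell_r)$ is contained in $B(M)$.
\end{thm}

Now we turn to modular forms. Let $N$ be square-free and prime to $p$. Let $\rho$ be the Galois representation attached either to a $p$-ordinary cuspidal eigenform of weight at least two on $\Gamma_0(N)\cap\Gamma_1(p^n)$, with coefficients in $R=\mathcal O$, or to a Hida family of such forms, with coefficients in a normal domain $R=\I$. We assume the following condition.
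\begin{list}{}{}
\item[(Eis)] The residual representation of $\rho$ is reducible and the ideal of reducibility of $\rho$ is principal.
\end{list}
Principality is automatic when $R=\mathcal O$. Under (Eis), $\rho$ has a stable free lattice $\TT^{\min}$ whose reduction is non-split with trivial subrepresentation (Lemma \ref{min}). This is the minimal lattice of \cite{Ya}.

\begin{cor}\label{mod}
Let $r\geq1$. For a set of $r$-tuples of primes of density one, the following holds for every $\rho$ of level $N=\ell_1\cdots\ell_r$ satisfying (Eis). If $p$ is regular, or if the reduction of $\TT^{\min}$ is ramified at some $\ell_j$, then
\[
\mu(\TT^{\min}\otimes\omega^i)=0\quad\text{for all }i.
\]
For a Hida family, the two-variable characteristic ideal of $X(\TT^{\min}\otimes\omega^i)$ is then divisible by no height-one prime of $\I$.
\end{cor}

At prime level we determine the $\lambda$-invariant as well. Recall that for $p\geq5$ and every prime $N\equiv1\pmod p$, there is a newform of weight two and level $N$ with residual semi-simplification $\mathbf 1\oplus\omega$ \cite{Ma}.

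\begin{thm}\label{law}
Let $p\geq5$. To each prime $N\equiv1\pmod p$ one can attach $\lambda(N)\in\{0,2,4,\dots,\infty\}$ with the following properties.
\begin{enumerate}
\item[(1)] Let $\rho$ come from an eigenform of level $N$ as above, of any weight, with residual semi-simplification $\mathbf 1\oplus\omega$. Then $\mu(\TT^{\min})=0$ if and only if $\lambda(N)<\infty$, and in that case $\lambda(\TT^{\min})=\lambda(N)$.
\item[(2)] For each $j\geq0$, the primes with $\lambda(N)=2j$ have density
\[
\Big(1-\frac1p\Big)\frac1{p^{\,j}}
\]
among the primes $N\equiv1\pmod p$.
\item[(3)] We have $\lambda(N)=0$ if and only if $p$ is not a $p$-th power modulo $N$.
\end{enumerate}
\end{thm}

Statement (3) agrees with the analytic result of \cite{PW}. The law in (2) is that of a random power series with a functional equation of sign $+1$.

Finally we consider elliptic curves. By theorems of Serre and Mazur, a semistable curve over $\Q$ with an isogeny of prime degree $p\geq5$ is isogenous to a curve with a rational point of order $p$, and $p$ is $5$ or $7$. The curves with such a point are
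\[
E_t:\ y^2+(1-c)xy-ay=x^3-ax^2,\qquad
(a,c)=\begin{cases}(t,\,t)&(p=5),\\(t^3-t^2,\,t^2-t)&(p=7),\end{cases}
\]
with $t\in\Q$ \cite{Ku}. Let $P(u,v):=u^2-11uv-v^2$ if $p=5$, and $P(u,v):=u^3-8u^2v+5uv^2+v^3$ if $p=7$. For $t=u/v$ in lowest terms, $E_t$ is semistable if and only if $p\nmid P(u,v)$.

\begin{thm}\label{ell}
Let $p\in\{5,7\}$. Among the coprime pairs $(u,v)$ with $|u|,|v|\leq H$ and $p\nmid P(u,v)$, the proportion for which
\[
\mu(T_pE_{u/v}\otimes\omega^i)=0\quad\text{for all }i
\]
tends to $1$ as $H\to\infty$.
\end{thm}

\begin{rem}
Our results fall short of the full conjecture. They allow an exceptional set of density zero. They do not prove that $\LL$ is injective on the fixed space $B(M)$, which contains the classes of tame level one at irregular primes. They concern Selmer groups only, and say nothing about the residually irreducible case.

The description of residually reducible Selmer groups by cup products of cyclotomic units is due to Sharifi \cite{Sh1,Sh2}, for classes coming from ideal class groups. Massey products were brought to Mazur's Eisenstein ideal by Wake and Wang-Erickson \cite{WWE}. The proof of Theorem \ref{rec}(3) is modelled on R\'edei reciprocity and the method of governing fields (cf.\ \cite{St}), with the finite governing field replaced by an infinite one.
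\end{rem}

\begin{notation}
Cochains are continuous and $\Fr_\ell$ is an arithmetic Frobenius element. We write $\ord$ for $\ord_T$, and $\iota$ for the involution of $\K$ induced by inversion on $\Gamma$. For a finite $\F[G_N]$-module $W$ we put $W_\Omega:=W\otimes\Omega(\kappa)$ and $W_\K:=W\otimes\K(\kappa)$. Note that $s_\ell=\ord(\kappa(\Fr_\ell)-1)$ is a power of $p$. All constructions commute with finite extension of $\F$, so in \S2 and \S3 we take $\F'=\F$.
\end{notation}

\section{Preliminaries on residual Selmer groups}
For $G=G_N$ or $G_{\Q_\ell}$, the $\Omega$-module $H^i(G,W_\Omega)$ is finitely generated, and $H^i(G,W_\K)=H^i(G,W_\Omega)\otimes\K$. Local duality, Poitou--Tate duality and the Euler characteristic formulas hold with coefficients in $\K$ \cite[Chapters 4 and 5]{Ne}. By applying $\iota$, the next lemma also holds with $\kappa^{-1}$ in place of $\kappa$.

\begin{lem}\label{coh}
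Let $\theta:G_N\to\F^\times$ be a character.
\begin{enumerate}
\item[(1)] For $\ell\neq p$ we have $H^i(\Q_\ell,\theta_\K)=0$ for all $i$.
\item[(2)] The space $H^i(\Q_p,\theta_\K)$ is a line for $i=1$ and is zero otherwise.
\item[(3)] The space $H^i(G_N,\theta_\K)$ is zero unless $i=1$ and $\theta$ is odd. In that case it is a line, which maps isomorphically to $H^1(\Q_p,\theta_\K)$.
\end{enumerate}
\end{lem}
\begin{proof}
The character $\kappa$ has infinite order on every decomposition group at a finite prime. So all $H^0$ vanish, and the local $H^2$ vanish by duality. The local Euler characteristic formula gives (1) and (2).

Let $K$ be the abelian field cut out by $\theta$ and $\omega$, and let $K_n$ be the layers of $K\Q_\infty$. By the theorem of Ferrero and Washington \cite{FW}, the $p$-rank of the class group of $K_n$ is bounded. So is the number of primes of $K_n$ above $Np$. Hence $H^2(\mathcal O_{K_n}[1/Np],\mu_p)$ has bounded order. Since $p\nmid[K:\Q]$, Shapiro's lemma shows that
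\[
H^2(G_N,\theta_\Omega)/T^{p^n}=H^2(G_N,\theta_\Omega/T^{p^n})
\]
has bounded order. Thus $H^2(G_N,\theta_\K)=0$, and the global Euler characteristic formula gives the dimension of $H^1$. By (1), the kernel of restriction to $\Q_p$ is dual to a subspace of $H^2(G_N,\K(\omega\theta^{-1}\kappa^{-1}))$, which is zero.
\end{proof}

In the rest of this section $\TT$ is an ordinary lattice for $G_N$, with reduction $(V,V^+)$, and $V^-:=V/V^+$. Let $\mathcal H\subset G_N$ be the subgroup fixing $\Q_\infty$, and let $D\subset\mathcal H$ be a decomposition group at $p$. Put
\[
S(A):=\mathrm{Ker}\left[H^1(\mathcal H,A)\to H^1(D,A^-)\right],
\]
and define $S(V)$ in the same way.

\begin{lem}\label{crit}
We have $\mu(\TT)=0$ if and only if $H^1(G_N,V_\K)\to H^1(\Q_p,V^-_\K)$ is injective.
\end{lem}
\begin{proof}
Let $Y$ be $A$ or $A^-$, and let $G$ be a closed subgroup of $G_\Q$ acting on $Y$. The cochain modules $C^j(G,Y)$ are injective over $R$. So there is a spectral sequence
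\[
\mathrm{Ext}^i_R(\F,H^j(G,Y))\Rightarrow H^{i+j}(G,Y[\mm]).
\]
As $Y^G$ is Artinian, the map $H^1(G,Y[\mm])\to H^1(G,Y)[\mm]$ has finite kernel and cokernel.

It follows that $H^1(\Q_{\infty,v},A)$ is cofinitely generated over $R$ for $v\nmid p$. The kernel of $H^1(D,A^-)\to H^1(I_p,A^-)$ is a subquotient of $A^-$. Hence $\mu(\TT)=0$ if and only if $S(A)$ is cofinitely generated. By Nakayama's lemma this means that $S(A)[\mm]$ is finite, and by the first paragraph it means that $S(V)$ is finite.

By Shapiro's lemma, $S(V)$ is the kernel of
\[
H^1(G_N,V_\K/V_\Omega)\to H^1(\Q_p,V^-_\K/V^-_\Omega).
\]
Its $\Omega$-corank is the dimension of the kernel of the map in the statement.
\end{proof}

The following lemma is the argument of Greenberg and Vatsal.

\begin{lem}\label{easy}
Suppose that the composition factors of $V$ are an even character $\theta^+$ and an odd character $\theta^-$, distinct on $G_{\Q_p}$. If $G_{\Q_p}$ acts on $V^+$ by $\theta^+$, then $\mu(\TT)=0$.
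\end{lem}
\begin{proof}
If $\theta^-$ is a subrepresentation, it maps isomorphically onto $V^-$, and $H^1(G_N,\theta^-_\K)\cong H^1(G_N,V_\K)$. Otherwise $V^+$ is $G_N$-stable and $H^1(G_N,V_\K)\cong H^1(G_N,V^-_\K)$. In both cases we conclude by Lemma \ref{coh}(3) and Lemma \ref{crit}.
\end{proof}

For a bounded complex $C$ of $\Omega$-modules with finitely generated cohomology, put
\[
\chi(C):=\sum_i(-1)^i\,\mathrm{length}\,H^i(C)_{\mathrm{tors}}.
\]
Let $C_N(V):=\mathrm{Cone}\big(\RG(G_N,V_\Omega)\to\RG(\Q_p,V^-_\Omega)\big)[-1]$.

\begin{lem}\label{euler}
Suppose that $R=\mathcal O$, that $\TT$ lifts some $b\in B$, that $\TT[1/p]$ is irreducible and that $\mu(\TT)=0$. Then $C_N(V)$ has finite cohomology and
\[
\lambda(\TT)+\sum_{\ell\mid N}s_\ell\, e_\ell(\TT[1/p])=\chi(C_N(V)).
\]
\end{lem}
\begin{proof}
The complex $C_N(V)\otimes\K$ is acyclic by Lemmas \ref{coh} and \ref{crit}. Let $C:=\mathrm{Cone}(\RG(\mathcal H,A)\to\RG(D,A^-))[-1]$. By Shapiro's lemma, the same construction for $V$ in place of $A$ gives $C_N(V)[1]$. Multiplication by a uniformizer therefore yields an exact triangle $C_N(V)[1]\to C\to C$. So the cohomology of $C$ is cofinitely generated over $\mathcal O$, and
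\begin{equation}\label{alt}
\chi(C_N(V))=-\sum_i(-1)^i\,\mathrm{corank}_{\mathcal O}H^i(C).
\end{equation}

The $\mathcal H$-invariants of $\TT[1/p]$ and of its Kummer dual are $G_N$-stable subspaces. They are proper because complex conjugation acts non-trivially, so they vanish. In particular $A^{\mathcal H}$ and $H^0(C)$ are finite. The group $H^2(\mathcal H,V)$ is a quotient of $H^2(G_N,V_\K)=0$, so $H^2(\mathcal H,A)=0$. Also $\mathrm{cd}_pD=1$. Hence $H^i(C)=0$ for $i\geq3$, and $H^2(C)$ is the cokernel of $H^1(\mathcal H,A)\to H^1(D,A^-)$.

Let $S'$ be the kernel of $H^1(\mathcal H,A)\to H^1(I_p,A^-)$, and let $H^1_{\mathrm{ur}}$ be the kernel of $H^1(D,A^-)\to H^1(I_p,A^-)$. We use \cite[Proposition 2.1, Corollary 2.3, Proposition 2.4]{GV}. They apply because the Selmer group is cotorsion and the Kummer dual has no $\mathcal H$-invariants. They say that the global-to-local map defining the Selmer group is surjective, and that
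\[
\mathrm{corank}\,S'=\lambda(\TT)+\sum_{\ell\mid N}s_\ell\, e_\ell(\TT[1/p]).
\]
The surjectivity gives the first of the exact sequences
\begin{gather*}
0\to S(A)\to S'\to H^1_{\mathrm{ur}}\to H^2(C)\to0,\\
A^{\mathcal H}\to H^0(D,A^-)\to H^1(C)\to S(A)\to0.
\end{gather*}
The modules $H^0(D,A^-)$ and $H^1_{\mathrm{ur}}$ are the kernel and cokernel of $\Fr_p-1$ on $(A^-)^{I_p}$, so they have the same corank. Thus the right side of \eqref{alt} equals $\mathrm{corank}\,S'$.
\end{proof}

\section{Proof of Theorem \ref{rec}}
Put $\alpha:=\varphi\kappa$ and $\beta:=\omega\psi^{-1}\kappa^{-1}$, so that $\alpha\beta=\eta$. Both $\varphi$ and $\omega\psi^{-1}$ are odd. By Lemma \ref{coh} we may choose cocycles
\[
x\in Z^1(G_{N_1},\K(\alpha)),\qquad y\in Z^1(G_{N_1},\K(\beta))
\]
with non-zero classes. These classes span the corresponding $H^1$ over every $G_N$ and over $\Q_p$. We will rescale $x$ by a power of $T$ in Step \ref{s2}. Cup products of cochains are formed with the multiplication of $\K$.

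\begin{step}\label{s1}
We define $\LL$ and prove (1). Let $b\in B(N)$. Represent it by the unique cocycle, also written $b$, which vanishes on $G_{\Q_p}$. Then $V_b$ has a basis $e_1,e_2$ with
\[
ge_1=\psi(g)e_1,\qquad ge_2=\varphi(g)(b(g)e_1+e_2),\qquad V_b^+=\F e_2.
\]
Since $H^1(G_N,\psi_\K)=H^2(G_N,\psi_\K)=0$, there is a cochain $w\in C^1(G_N,\psi_\K)$, unique up to a coboundary, with
\[
dw=-b\cup x.
\]
This equation says that $\tilde x:=we_1+xe_2$ is a cocycle. Its class spans $H^1(G_N,(V_b)_\K)$. The restriction of $w$ to $G_{\Q_p}$ is a cocycle, and it is the image of $\tilde x$ in $(V_b^-)_\K=\psi_\K$. We define
\[
\LL(b):=\inv_p(w\cup y)\in\K.
\]
This is linear in $b$ and independent of $N$. The local pairing is perfect and $y$ is non-zero at $p$. So $\LL(b)\neq0$ if and only if $w$ is non-zero in $H^1(\Q_p,\psi_\K)$. Now (1) follows from Lemma \ref{crit}.
\end{step}

\begin{step}\label{s2}
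We prove (2). Suppose that the only cohomology of $C\otimes\K$ is a line in degree one, spanned by $e$. Write $e=fe_0$, where $e_0$ generates $H^1(C)$ modulo torsion, and put $\chi(C,e):=\chi(C)-\ord f$. If $e$ lies in $H^1(C)$, this is the Euler characteristic of the cone of $e:\Omega[-1]\to C$. Hence these numbers are additive in an exact triangle in which one term has finite cohomology and the map between the other two matches the chosen vectors.

Let $y^*\in H^1(\Q_p,\psi_\K)$ be the class with $\inv_p(y^*\cup y)=1$. Then $\tilde x$ maps to $\LL(b)y^*$. We apply additivity to $0\to\psi\to V_b\to\varphi\to0$ and to the triangle defining $C_N(V_b)$. When $\LL(b)\neq0$ this gives $\chi(C_N(V_b))=\ord\LL(b)+c(N)$, where
\begin{equation}\label{cN}
c(N):=\chi(\RG(G_N,\psi_\Omega))+\chi(\RG(G_N,\varphi_\Omega),x)-\chi(\RG(\Q_p,\psi_\Omega),y^*)
\end{equation}
does not depend on $b$.

Let $\ell\nmid Np$ and $\theta\in\{\psi,\varphi\}$. By the localization sequence, the cone of $\RG(G_N,\theta_\Omega)\to\RG(G_{N\ell},\theta_\Omega)$ has cohomology only in degree two, where it is $\Omega/(\theta\omega^{-1}\kappa(\Fr_\ell)-1)$. This module has length $s_\ell e_\ell(\theta)$. Hence
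\[
c(N)-\sum_{\ell\mid N}s_\ell\big(e_\ell(\psi)+e_\ell(\varphi)\big)
\]
is independent of $N$. Replacing $x$ by $T^mx$ lowers it by $m$. We normalize $x$ so that it is zero. Then (2) follows from Lemma \ref{euler}, since the terms of the sum in (2) vanish at the primes where $\TT$ is unramified.
\end{step}

\begin{step}\label{s3}
We construct $\Phi$. Write $x\cup y=\sum_jc_jT^j$ with $c_j\in Z^2(G_{N_1},\eta)$. Each $c_j$ is trivial at every $\ell\neq p$, because $x$ is a coboundary there. It is trivial at $p$, because $H^2(\Q_p,\eta)=0$ by ($p$-dist) and local duality. The field cut out by $\eta$ and $\omega$ has degree prime to $p$. So the Hasse principle for its Brauer group shows that $c_j$ vanishes in $H^2(G_\Q,\eta)$. The group $H^2(G_{N_1},\eta)$ is finite, so all the $c_j$ become coboundaries on a single $G_{N_0}$. Working coefficient by coefficient, we obtain $z\in C^1(G_{N_0},\K(\eta))$ with
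\[
dz=-x\cup y.
\]
If $H^2(G_{N_1},\eta)=0$ we take $N_0=N_1$. If $x$ and $y$ take values in $\Omega$, we choose $z$ with values in $\Omega$. The cocycle relations say that
\[
\varrho:=\begin{pmatrix}\eta&\beta x&z\\0&\beta&y\\0&0&1\end{pmatrix}
\]
is a representation of $G_{N_0}$. For $\eta(\sigma)=1$ and $\kappa(\sigma)\neq1$ we define
\begin{equation}\label{Phi}
\Phi(\sigma):=z(\sigma)+\frac{x(\sigma)y(\sigma)}{\alpha(\sigma)-1}.
\end{equation}
\end{step}

\begin{step}\label{s4}
We prove (3). Let $b\in B(N)$ with $N_0\mid N$, and consider the cochain
\[
\xi:=w\cup y+b\cup z\in C^2(G_N,\K(\omega)).
\]
We have $d\xi=-b\cup x\cup y+b\cup x\cup y=0$. The reciprocity law for the Brauer group, applied to each coefficient, gives $\sum_{\ell\mid Np}\inv_\ell\xi=0$. Since $b$ vanishes on $G_{\Q_p}$, we have $\inv_p\xi=\LL(b)$.

Let $\ell\neq p$. On $G_{\Q_\ell}$ we have $x=da_\ell$ for a unique $a_\ell\in\K(\alpha)$. The cochains $w-b\cup a_\ell$ and $z_\ell:=z+a_\ell\cup y$ are cocycles, and
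\[
\xi=(w-b\cup a_\ell)\cup y+b\cup z_\ell.
\]
The first term is a coboundary because $H^1(\Q_\ell,\psi_\K)=0$. Hence
\begin{equation}\label{redei}
\LL(b)=-\sum_{\ell\mid N}\inv_\ell(b\cup z_\ell),
\end{equation}
and $z_\ell$ does not depend on $b$. Let $\LL_0(b)$ be the contribution of the primes $\ell\mid N_0$. It factors through the finite group $\bigoplus_{\ell\mid N_0}H^1(\Q_\ell,\psi\varphi^{-1})$.

For $\ell\nmid N_0p$ the cocycle $z_\ell$ is unramified. If $\eta(\Fr_\ell)\neq1$, then $z_\ell$ is a coboundary, and $b$ is unramified at $\ell$ because Frobenius acts on $H^1(I_\ell,\psi\varphi^{-1})$ by $\eta^{-1}$. If $\eta(\Fr_\ell)=1$, let $u_\ell$ be the unramified cocycle with $u_\ell(\Fr_\ell)=1$. Since $a_\ell=x(\Fr_\ell)/(\alpha(\Fr_\ell)-1)$, we have $z_\ell=\Phi(\Fr_\ell)u_\ell$. Put $r_\ell(b):=-\inv_\ell(b\cup u_\ell)$. The unramified subgroups are exact annihilators of each other, so $r_\ell(b)\neq0$ if and only if $b$ ramifies at $\ell$. This proves (3).
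\end{step}

\begin{step}\label{s5}
We prove (4). Let $E_{13}$ be the matrix unit. For $\sigma$ in the domain of $\Phi$, a direct computation gives
\[
(\varrho(\sigma)-1)(\varrho(\sigma)-\beta(\sigma))=(1-\beta(\sigma))\Phi(\sigma)E_{13}.
\]
Since $\varrho(g)E_{13}\varrho(g)^{-1}=\eta(g)E_{13}$, the conjugation formula follows.

Let $U\subset G_{N_0}$ be the common kernel of $\psi,\varphi,\omega,\kappa$. On $U$ the maps $x$ and $y$ are homomorphisms. They are non-zero, because a non-trivial character of the abelian group $G_{N_0}/U$ has no cohomology. A group is not the union of two proper subgroups, so there is $g\in U$ with $x(g)y(g)\neq0$. For $h\in U$ and $\gamma\in G_{N_0}$ we have
\begin{equation}\label{conj}
x(\gamma h\gamma^{-1})=\alpha(\gamma)x(h),\qquad y(\gamma h\gamma^{-1})=\beta(\gamma)y(h).
\end{equation}
Let $U':=\{\tau\in U\mid x(\tau)=y(\tau)=0\}$. It contains the commutators of $U$, and
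\begin{equation}\label{comm}
z([h,h'])=x(h)y(h')-x(h')y(h)\qquad(h,h'\in U).
\end{equation}
Take $h=g$ and $h'=\gamma g\gamma^{-1}$, with $\gamma$ in the kernel of $\psi,\varphi,\omega$. The right side of \eqref{comm} becomes $x(g)y(g)(\kappa(\gamma)^{-1}-\kappa(\gamma))$. Hence $z(U')$ is infinite.

For $\tau\in U'$ we have $\Phi(\sigma\tau)=\Phi(\sigma)+z(\tau)$. So every fibre of $\Phi$ has infinitely many pairwise disjoint translates, and therefore has measure zero. This completes the proof of Theorem \ref{rec}.\qed
\end{step}

\section{Application to residually reducible Hida deformations}

\subsection{Vanishing of the $\mu$-invariant for almost all levels}

\begin{proof}[Proof of Theorem \ref{dens}]
Let $\mathcal E\subset\K$ be the $\F$-span of the image of $\LL_0$ and of the $\Phi(\Fr_\ell)$ with $\ell\mid M$, $\ell\nmid N_0$ and $\eta(\Fr_\ell)=1$. It is a finite set. Let $\mathcal Z\subset G_{N_0}^r$ consist of the tuples $(\sigma_j)$ such that either $\kappa(\sigma_j)=1$ for some $j$, or some non-trivial $\F$-linear combination of the $\Phi(\sigma_j)$ with $\eta(\sigma_j)=1$ lies in $\mathcal E$.

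The set $\mathcal Z$ is closed. By Theorem \ref{rec}(4) it is stable under conjugation in each coordinate, and by Fubini's theorem it has measure zero. So its image in a suitable finite quotient of $G_{N_0}^r$ has arbitrarily small proportion. By the Chebotarev density theorem, the tuples of distinct primes $\ell_j\nmid MN_0p$ with $(\Fr_{\ell_j})_j\notin\mathcal Z$ have density one.

Take such a tuple, and let $b\in B(M\ell_1\cdots\ell_r)$ satisfy $\LL(b)=0$. By Theorem \ref{rec}(3), $b$ is unramified at every $\ell_j$. Thus $b\in B(M)$.
\end{proof}

Let $\rho$ be as in \S1 and assume (Eis). Inertia at the primes dividing $N$ acts unipotently, so the residual characters are powers of $\omega$. By Wiles \cite[Theorem 2.2.2]{Wi}, $\rho|_{G_{\Q_p}}$ has a stable line with unramified quotient. Hence the residual characters are $\mathbf 1$ and $\omega^k$ with $k$ odd, and the ordinary line carries $\omega^k$.

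\begin{lem}\label{min}
The representation $\rho$ has an ordinary lattice $\TT^{\min}$ which lifts a non-zero class $b\in B(N)\otimes\F'$ for the pair $(\psi,\varphi)=(\mathbf 1,\omega^k)$.
\end{lem}
\begin{proof}
This is Ribet's argument. Choose a basis in which complex conjugation is $\mathrm{diag}(1,-1)$. The diagonal entries of $\rho$ lie in $R$. Let $\mathfrak B$ and $\mathfrak C$ be the $R$-modules generated by the upper right and the lower left entries. Their product is the ideal of reducibility, which is non-zero, principal and contained in $\mm$. So $\mathfrak B$ is invertible, hence principal. After rescaling a basis vector we have $\mathfrak B=R$ and $\mathfrak C\subset\mm$.

The basis now spans a stable lattice whose reduction has the even character as a subrepresentation. The reduction is non-split, since the $(-1)$-eigenline of complex conjugation is not stable. Some element of $G_{\Q_p}$ has eigenvalues in $R$ which are distinct modulo $\mm$. So the ordinary line cuts out a direct summand of the lattice. Its reduction is a $G_{\Q_p}$-stable complement to the trivial subrepresentation.
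\end{proof}

\begin{proof}[Proof of Corollary \ref{mod}]
For odd $i$ we use Lemma \ref{easy}. For even $i$, the lattice $\TT^{\min}\otimes\omega^i$ lifts the class $b$ of Lemma \ref{min}, for the pair $(\omega^i,\omega^{i+k})$. We apply Theorem \ref{dens} with $M=1$ to these finitely many pairs. By Theorem \ref{rec}(1), it is enough to see that $b\notin B(1)\otimes\F'$.

This is clear if $b$ ramifies at some $\ell_j$. A class in $B(1)$ restricts to an everywhere unramified homomorphism over $\Q(\mu_p)$, so $B(1)=0$ if $p$ is regular. Finally, an $\I[[T]]$-module which is finitely generated over $\I$ is killed by a monic polynomial in $T$. This gives the last assertion.
\end{proof}

\subsection{Distribution of the $\lambda$-invariant at prime level}
In this subsection $p\geq5$, $\F=\F_p$ and $(\psi,\varphi)=(\mathbf 1,\omega)$, so that $\eta=\omega^2$. Since $p$ does not divide the numerator of $B_2=1/6$, Herbrand's theorem gives $B(1)=0$. By Poitou--Tate duality and the global Euler characteristic formula,
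\begin{equation}\label{van}
H^2(G_1,\omega^2)=0,\qquad H^1(G_1,\omega^2)=0.
\end{equation}
Thus $N_0=1$.

We have $H^0(G_1,\mu_p)=H^2(G_1,\mu_p)=0$, and $H^1(G_1,\mu_p)$ is spanned by the Kummer class of $p$. Hence $H^2(G_1,\omega_\Omega)=0$ and $H^1(G_1,\omega_\Omega)$ is free of rank one. We take for $x$ an $\Omega$-valued cocycle representing a generator, and we put $y:=x^\iota$. Modulo $T$, both represent a non-zero multiple of the Kummer class of $p$.

\begin{lem}\label{norm}
This choice satisfies the normalization of Step \ref{s2}, that is, $c(1)=0$.
\end{lem}
\begin{proof}
The middle term of \eqref{cN} is zero. Let $G$ be $G_1$ or $G_{\Q_p}$. Since $H^2(G,\F_p)=0$, we have $H^2(G,\mathbf 1_\Omega)=0$. Also $H^1(G,\mathbf 1_\Omega)_{\mathrm{tors}}=H^0(G,\mathbf 1_\K/\mathbf 1_\Omega)$ has length one. So $\chi(\RG(G,\mathbf 1_\Omega))=-1$ for both groups.

The map $H^1(\Q_p,\mathbf 1_\Omega)\to H^1(\Q_p,\F_p)$ is surjective, and the class of $p$ pairs non-trivially with the target. So pairing with $y$ maps $H^1(\Q_p,\mathbf 1_\Omega)$ onto $\Omega$. This means that $y^*$ generates it modulo torsion. Hence $c(1)=-1+0+1=0$.
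\end{proof}

For $\sigma\in\mathrm{Ker}\,\omega$ put
\[
\Delta(\sigma):=(\kappa(\sigma)-1)z(\sigma)+x(\sigma)y(\sigma)\in\Omega.
\]
This function is continuous, and it equals $(\kappa(\sigma)-1)\Phi(\sigma)$ when $\kappa(\sigma)\neq1$. For a prime $N\equiv1\pmod p$ we define
\[
\lambda(N):=\ord\Delta(\Fr_N)=s_N+\ord\Phi(\Fr_N).
\]

\begin{proof}[Proof of Theorem \ref{law}]
We prove (1). The class $b$ of Lemma \ref{min} ramifies at $N$, because $B(1)=0$. So $\LL(b)$ is a non-zero constant times $\Phi(\Fr_N)$. Moreover $\rho$ is ramified at $N$ with unipotent inertia, so $e_N(\rho)=1$, while $e_N(\psi)=e_N(\varphi)=1$. Now (1) follows from Theorem \ref{rec} and Lemma \ref{norm}.

For (3), note that $\Delta(\Fr_N)$ is a unit if and only if $x(\Fr_N)$ is. This holds if and only if $N$ does not split completely in $\Q(\mu_p,p^{1/p})$.

It remains to prove that $\lambda(N)$ is even or infinite, and to prove (2). Put $\pi:=T/(2+T)$. This is a uniformizer with $\pi^\iota=-\pi$. The eigenspaces of $\iota$ on $\Omega$ are $\Omega^+=\F_p[[\pi^2]]$ and $\Omega^-=\pi\Omega^+$.

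The pointwise product $xy$ satisfies $d(xy)=-x\cup y-y\cup x$, and we have $dz^\iota=-y\cup x$. So $z+z^\iota-xy$ is a cocycle with values in $\Omega(\omega^2)$. By \eqref{van} it is a coboundary, and therefore it vanishes on $\mathrm{Ker}\,\omega$. On this group we may thus write
\[
z=\tfrac12xx^\iota+z^-\qquad\text{with }z^-\text{ taking values in }\Omega^-.
\]
Put $\delta:=2(\kappa-1)/(\kappa+1)$, which also takes values in $\Omega^-$. Then
\begin{equation}\label{Delta}
\frac{2}{\kappa+1}\,\Delta=xx^\iota+\delta z^-.
\end{equation}
The right side lies in $\Omega^+$, so its order is even or infinite.

Let $U$ and $U'$ be as in Step \ref{s5}. By \eqref{conj}, $x(U)$ is an ideal of $\Omega$. It contains a unit, because $p$ is not a $p$-th power in $\Q(\mu_{p^\infty})$. So $x(U)=\Omega$. By \eqref{comm}, $z(U')$ contains $f-f^\iota$ for every $f\in\Omega$. It is contained in $\Omega^-$, since $z=z^-$ on $U'$. So $z(U')=\Omega^-$.

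Now let $\sigma$ be Haar distributed in a coset of $U$ in $\mathrm{Ker}\,\omega$, on which $\kappa\neq1$. Then $\delta(\sigma)$ is constant, and its order $s$ is a power of $p$. By the previous paragraph, $(x(\sigma),z^-(\sigma))$ is Haar distributed in $\Omega\times\Omega^-$. In particular $\delta z^-$ is Haar distributed in $\pi^{s+1}\Omega^+$, independently of $x$. We compute the probability that $\ord\Delta\geq2j$.
\begin{enumerate}
\item[(a)] If $2j\leq s+1$, the condition says that $\ord x\geq j$. This has probability $p^{-j}$.
\item[(b)] If $2j>s+1$, we need $\ord x\geq(s+1)/2$, which has probability $p^{-(s+1)/2}$. Given this, \eqref{Delta} is Haar distributed in $\pi^{s+1}\Omega^+$. So the total probability is again $p^{-j}$.
\end{enumerate}
Hence $\{\sigma\in\mathrm{Ker}\,\omega\mid\ord\Delta(\sigma)\geq2j\}$ has relative measure $p^{-j}$. This set is open, closed and stable under conjugation. The Chebotarev density theorem gives (2).
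\end{proof}

\begin{rem}\label{LYrem}
The proof shows that the same law holds among the primes $N\equiv1\pmod p$ with $s_N=1$. For such $N$, let $L_N$ be the field of degree $p(p-1)$ cut out by $V_b$, where $0\neq b\in B(N)$.

The $p$-ranks of the class groups in the cyclotomic tower of $L_N$ are bounded in terms of $p$ alone. Indeed, $\F_p[\mathrm{Gal}(L_N/\Q)]$ has $p(p-1)$ composition factors $\omega^j$. By Step \ref{s2}, the length of $H^2(G_N,\omega^j_\Omega)$ exceeds that of $H^2(G_1,\omega^j_\Omega)$ by at most one. So by Shapiro's lemma, $H^2(\mathcal O_L[1/Np],\mu_p)$ is bounded for all layers $L$. The number of primes of $L$ above $Np$ is bounded as well.

On the other hand, $\lambda(N)$ takes every even value. Thus the Selmer group cannot be bounded by the class groups of the division field together with local terms.

The argument outlined in the introduction of \cite{LY} deduces $\mu=0$ from the classical $\mu$-invariant of $\Q(E[p])$. As we read it, it fixes one decomposition $E[p]=\F_p\oplus\F_p(\omega)$ over this field and uses the second summand as the ordinary line at every prime above $p$. In the non-split case there are $p$ such primes, and their ordinary lines are the $p$ different complements of the first summand. The Selmer condition controls the first component of a class at only one of these primes. We do not see how to get around this point.
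\end{rem}

\section{Elliptic curves with a point of order five or seven}
We prove Theorem \ref{ell} in this section. Let $p\in\{5,7\}$, and let $\mathcal P(H)$ be the set of pairs in the theorem. It has $\asymp H^2$ elements, and we ignore the finitely many pairs for which $E_{u/v}$ is singular.

The homogenized equation of $E_{u/v}$ has discriminant $(uv)^5P(u,v)$ if $p=5$, and $(uv(u-v))^7P(u,v)$ if $p=7$. The invariant $c_4$ is prime to $uv$, respectively to $uv(u-v)$, and its resultant with $P$ is, up to sign, a power of $p$. So $E_{u/v}$ is semistable for $(u,v)\in\mathcal P(H)$. By Tate's parametrization, its $p$-torsion ramifies at $\ell\neq p$ if and only if $p\nmid\ord_\ell P(u,v)$. The reduction at $p$ is good ordinary or multiplicative, and the ordinary line carries $\omega$. Hence $T_pE_{u/v}$ lifts a class $b_{u/v}\in B$ for the pair $(\mathbf 1,\omega)$.

The form $P$ has splitting field $\Q(\mu_p)^+$, and its discriminant is a power of $p$. Let $\nu(d)$ be the number of roots of $P(t,1)$ modulo $d$. For a prime $\ell\neq p$ and $a\geq1$, we have $\nu(\ell^a)=(p-1)/2$ if $\ell\equiv\pm1\pmod p$, and $\nu(\ell^a)=0$ otherwise.

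Odd $i$ are covered by Lemma \ref{easy}. So we fix an even $i$ and take $(\psi,\varphi)=(\omega^i,\omega^{i+1})$. By \eqref{van} we have $N_0=1$. Rescaling $x$ and $y$ does not affect the vanishing of $\LL$, so we may assume that $x,y,z$ take values in $\Omega$. Let $q:=xy$ be the pointwise product.

\begin{lem}\label{pole}
Let $m,K\geq1$ satisfy $p^{K-1}\geq2m$. Suppose that $P(u,v)$ has at least one prime factor $\ell\equiv1\pmod{p^K}$, that each such prime divides it exactly once, and that the $q(\Fr_\ell)$ for these primes are linearly independent in $\Omega/T^m$. Then $\LL(b_{u/v})\neq0$.
\end{lem}
\begin{proof}
Let $s$ be the maximum of $s_\ell$ over the prime factors $\ell\equiv1\pmod p$ of $P(u,v)$. Then $s\geq p^{K-1}$. We use \eqref{Phi}. If $\ell\equiv-1\pmod p$, then $\Phi(\Fr_\ell)\in\Omega$. If $\ell\equiv1\pmod p$ and $s_\ell<s$, then $T^s\Phi(\Fr_\ell)\in T^{s-s/p}\Omega\subset T^m\Omega$.

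For the remaining primes we have $\ell\equiv1\pmod{p^K}$ and $\kappa(\Fr_\ell)-1\equiv c_\ell T^s\pmod{T^{2s}}$, with $c_\ell\in\F_p^\times$. The class $b_{u/v}$ ramifies at these primes. So Theorem \ref{rec}(3) gives
\[
T^s\LL(b_{u/v})\equiv\sum_{\ell}r_\ell(b_{u/v})\,c_\ell^{-1}q(\Fr_\ell)\not\equiv0\pmod{T^m},
\]
where the sum runs over the remaining primes.
\end{proof}

Here $U$ is the subgroup of $G_1$ fixing $\Q(\mu_{p^\infty})$. Let $\varepsilon(k,m)$ be the measure of the set of $(\sigma_1,\dots,\sigma_k)\in U^k$ for which the $q(\sigma_j)$ are linearly dependent in $\Omega/T^m$.

\begin{lem}\label{eps}
For fixed $k$ we have $\varepsilon(k,m)\to0$ as $m\to\infty$.
\end{lem}
\begin{proof}
The sets in question decrease to the set of tuples which are dependent in $\Omega$. By Fubini's theorem it suffices to show that the fibres of $q$ on $U$ have measure zero.

Take $g\in U$ with $q(g)\neq0$. By \eqref{conj}, for each $f\in\Omega$ with $f^\iota=f$ there is $g_f\in U$ with $x(g_f)=fx(g)$ and $y(g_f)=fy(g)$. For fixed $\sigma\in U$, the value $q(\sigma g_f)$ is a polynomial of degree two in $f$. So a fibre has infinitely many translates, no three of which have a common point. Hence it has measure zero.
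\end{proof}

\begin{lem}\label{large}
Fix $K_0\geq1$. For large $H$, the number of $(u,v)\in\mathcal P(H)$ such that $P(u,v)$ has a prime factor $\ell>15H^2$ with $\ell\equiv1\pmod{p^{K_0}}$ is $O(p^{-K_0}H^2)$, with an absolute implied constant.
\end{lem}
\begin{proof}
There is no such factor when $p=5$. Let $p=7$ and write $|P(u,v)|=d\ell$, so that $d\leq H$ and $7\nmid d$. Then $(u,v)$ lies in one of $\nu(d)$ lattices of index $d$ on which $P\equiv0\pmod d$. Since $P$ is an irreducible cubic, the non-zero vectors of such a lattice have length $\gg d^{1/3}$. So for $e$ prime to $d$, each residue class modulo $e$ contains $4H^2/(de^2)+O(H^{5/3}/d)$ points of the lattice with $|u|,|v|\leq H$.

We must have $P(u,v)\equiv\pm d\pmod{p^{K_0}}$. By homogeneity, this selects a proportion $O(p^{-K_0})$ of the classes modulo $p^{K_0}$. We must also have $n\nmid P(u,v)$ for every prime $n\leq H^{1/100}$ with $n\nmid7d$. This removes a proportion $g(n)=\nu(n)/n+O(n^{-2})$ of the classes modulo $n$, and $g(n)\leq1/4$.

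We have $\sum_{n\leq X}\nu(n)/n=\log\log X+O(1)$, the sum being over primes. So Selberg's upper bound sieve \cite[Theorem 4.1]{HR} bounds the contribution of each lattice by
\[
O\Big(\frac{p^{-K_0}H^2}{d\log H}\prod_{n\mid d}(1-g(n))^{-1}\Big).
\]
Finally,
\[
\sum_{d\leq H,\ 7\nmid d}\frac{\nu(d)}d\prod_{n\mid d}(1-g(n))^{-1}\leq\prod_{n\leq H}\Big(1+\frac{\nu(n)}n+O(n^{-2})\Big)\ll\log H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}]
We show that the hypotheses of Lemma \ref{pole} hold for almost all pairs. Probabilities refer to a uniformly chosen element of $\mathcal P(H)$. Fix a large constant $C$ and let $H\to\infty$. Put
\[
L:=\log\log H,\qquad Y_0:=\exp\exp\sqrt L,\qquad Y_1:=H^{1/L},
\]
and define $K$ by $C\leq L/p^K<pC$. Note that $K\to\infty$. Let $\mathcal Q$ be the set of primes $\ell\equiv1\pmod{p^K}$, and put $\mathcal Q':=\mathcal Q\cap(Y_0,Y_1]$.

We use two standard counts. First, a lattice of index $d$ contains $O(H^2/d+1)$ coprime pairs with $|u|,|v|\leq H$. Second, for fixed $k$ and distinct $\ell_1,\dots,\ell_k\in\mathcal Q'$ we have $\ell_1\cdots\ell_k=H^{o(1)}$, and hence, uniformly,
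\begin{equation}\label{indep}
\Pr\big(\ell_1\cdots\ell_k\mid P(u,v)\big)=(1+o(1))\prod_{j=1}^k\frac{p-1}{2\ell_j}.
\end{equation}

\emph{Primes outside $\mathcal Q'$.} By the first count and the Brun--Titchmarsh inequality, the probability that $P(u,v)$ has a prime factor $\ell\leq15H^2$ in $\mathcal Q\setminus\mathcal Q'$ is
\[
\ll\frac{\sqrt L+\log L}{p^K}+\frac1{\log H}=o(1).
\]
The prime factors $\ell>15H^2$ in $\mathcal Q$ contribute $o(1)$ by Lemma \ref{large}, since $K_0$ is arbitrary. By the first count again, the probability that $\ell^2\mid P(u,v)$ for some $\ell\in\mathcal Q'$ is $o(1)$.

\emph{The number of primes in $\mathcal Q'$.} Let $Z$ be the number of prime factors of $P(u,v)$ in $\mathcal Q'$. By the Siegel--Walfisz theorem,
\[
Z_0:=\sum_{\ell\in\mathcal Q'}\frac{p-1}{2\ell}\sim\frac{pL}{2p^K},
\]
so $C\leq Z_0\leq p^2C$ for large $H$. By \eqref{indep}, $Z$ has mean $Z_0+o(1)$ and variance at most $Z_0+o(1)$. By Chebyshev's inequality, $1\leq Z\leq2p^2C$ with probability $1-O(1/C)$.

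\emph{Linear independence.} Fix $m$. Let $L_m$ be the field cut out by $\alpha,\beta,x,y$ modulo $T^m$, and let $U_m$ be the image of $U$ in $\mathrm{Gal}(L_m/\Q)$. For large $K$ we have $\mathrm{Gal}(L_m(\mu_{p^K})/\Q(\mu_{p^K}))=U_m$. The field $L_m(\mu_{p^K})$ is unramified outside $p$ and has degree $O_m(L)$. So its discriminant $d_{m,K}$ satisfies $\log|d_{m,K}|\ll_mL^2$.

By \cite[Theorem 1.4]{LMO}, the number of primes up to $X$ with Frobenius in a given conjugacy class is at most an absolute constant times the expected number, once $\log X\gg(\log|d_{m,K}|)^2$. This holds for $X\geq Y_0$. So for each conjugacy class $\mathcal C$ of $\mathrm{Gal}(L_m(\mu_{p^K})/\Q)$ contained in $U_m$,
\[
\sum_{\ell\in\mathcal Q',\ \Fr_\ell\in\mathcal C}\frac1\ell\ll\frac{|\mathcal C|}{|U_m|}\,C,
\]
with an absolute implied constant. By \eqref{conj}, conjugation multiplies $q$ by an element of $\F_p^\times$, so linear dependence depends only on the conjugacy classes.

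Hence by \eqref{indep}, the probability that $P(u,v)$ has $k$ distinct prime factors in $\mathcal Q'$ whose $q(\Fr_\ell)$ are dependent in $\Omega/T^m$ is at most $(c_0C)^k\varepsilon(k,m)$, where $c_0$ is absolute. By Lemma \ref{eps}, we may choose $m$ in terms of $C$ so that the sum of these bounds over $k\leq2p^2C$ is at most $1/C$.

For large $H$ we have $p^{K-1}\geq2m$. Thus Lemma \ref{pole} applies with probability $1-O(1/C)-o(1)$. Since $C$ is arbitrary, $\LL(b_{u/v})\neq0$ with probability tending to $1$. Theorem \ref{rec}(1) now completes the proof.
\end{proof}

\end{document}
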